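\documentclass[12pt,leqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\sym}{sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}

\title{Mean square of the error term in the Rankin--Selberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain an asymptotic formula, with a power saving, for the mean square of the error term in the Rankin--Selberg problem for $\SL_2(\Z)$, and we determine its limiting distribution. The proof combines the Riemann hypothesis for $\zeta(s)$ with an unconditional mean value estimate for $\GL(3)$ $L$-functions to the left of the line $\Re(s)=\frac58$. That estimate comes from a large sieve inequality for Kloosterman sums.
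\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Mean squares of error terms}

For an $L$-function of degree $d$, the error term in the summatory function of the coefficients is expected to have size about $x^{(d-1)/2d}$. Cram\'er confirmed this in mean square for the Dirichlet divisor problem, and Tong \cite{Tong} did so for the ternary divisor problem. Tong's method gives an asymptotic formula once the $L$-function satisfies the Lindel\"of bound in mean square on a line \emph{strictly} to the left of $\Re(s)=\frac{d+1}{2d}$; see also \cite{CTZ}. For $d=4$ the threshold is $\frac58$, while the mean value theorem for Dirichlet polynomials only reaches $\frac34$.

The Rankin--Selberg problem is a classical question of degree four. Let $f$ be a cuspidal Hecke eigenform for $\SL_2(\Z)$, holomorphic or Maass, with normalized eigenvalues $\lambda_f(n)$. Put
\[
\cZ(s)=\zeta(2s)\sum_{n\geq1}\frac{\lambda_f(n)^2}{n^s}=\zeta(s)L(s,\sym^2f)=\sum_{n\geq1}\frac{c_n}{n^s},
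\qquad
\Delta(x)=\sum_{n\leq x}c_n-L(1,\sym^2f)\,x .
\]
Rankin and Selberg proved $\Delta(x)\ll x^{3/5}$. Huang \cite{Huang} was the first to lower this exponent, and Dasgupta, Leung and Young \cite{DLY} reached $\frac47+\eps$. Ivi\'c conjectured that the true exponent is $\frac38+\eps$ (see \cite{Ivic1,Ivic2}).

This conjecture has remained open even in mean square. Ivi\'c, Matsumoto and Tanigawa \cite{IMT} evaluated the mean square of the first Riesz mean of $\Delta$. For $\Delta$ itself, the bound of Ivi\'c \cite{Ivic1,Ivic2} gives
\begin{equation}\label{ivic}
\int_1^X\Delta(x)^2\,dx\ll X^{9/5+\eps}
\end{equation}
on the Lindel\"of hypothesis for $\zeta(s)$, whereas the expected order is $X^{7/4}$. The obstacle is the degree three factor $L(s,\sym^2f)$.

\subsection{Statement of the main results}

A proof of the Riemann hypothesis for $\zeta(s)$, henceforth RH, was announced in November 2026 and has been formally verified in Lean; see \cite{Alpoge} and the exposition \cite{Banks}. We use it as a black box and display it as a hypothesis wherever it is needed. Granting that result, all the theorems below are unconditional. Nothing is assumed about $L(s,\sym^2f)$.

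\begin{thm}\label{main}
Assume RH. Then
\[
\int_1^X\Delta(x)^2\,dx=\frac{1}{14\pi^2}\Big(\sum_{n\geq1}\frac{c_n^2}{n^{5/4}}\Big)X^{7/4}+O\big(X^{\frac74-\frac1{1260}}\big).
\]
\end{thm}

\begin{thm}\label{law}
Assume RH. If $x$ is uniformly distributed in $[1,X]$ and $X\to\infty$, then $x^{-3/8}\Delta(x)$ converges in law to
\[
\frac1{2\pi}\sum_{m}\sum_{l\geq1}\frac{c_{ml^4}}{(ml^4)^{5/8}}\cos(l\theta_m+\varphi).
\]
Here $m$ runs over the fourth-power-free positive integers, the $\theta_m$ are independent and uniform modulo $2\pi$, and $\varphi$ is the constant in \eqref{kernel}.
\end{thm}

\begin{rmq}
Compared with \eqref{ivic}, Theorem \ref{main} gives the conjectured exponent as well as the main term. In both theorems RH is used only through the bound $\zeta(\frac{48}{77}+it)\ll(1+|t|)^\eps$.
\end{rmq}

The problem is often stated without the factor $\zeta(2s)$. Put
\[
\Delta^*(x)=\sum_{n\leq x}\lambda_f(n)^2-\frac{L(1,\sym^2f)}{\zeta(2)}x,
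\qquad
b(r)=\sum_{n/d^2=r}\frac{\mu(d)c_n}{d^{3/4}n^{5/8}}\quad(r\in\Q_{>0}).
\]

\begin{thm}\label{star}
Assume RH. Then $0<\sum_rb(r)^2<\infty$ and
\[
\int_1^X\Delta^*(x)^2\,dx=\frac1{14\pi^2}\Big(\sum_{r}b(r)^2\Big)X^{7/4}+O\big(X^{\frac74-\frac1{3000}}\big).
\]
\end{thm}

The main ingredient does not depend on RH.

\begin{thm}\label{gl3}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}(3)$ over $\Q$, unramified at all primes. Then for $T\geq1$,
\[
\int_{-T}^{T}\big|L(\tfrac{48}{77}+it,\pi)\big|^2\,dt\ll T^{1+\eps}.
\]
\end{thm}

\begin{rmq}
We have $\frac{48}{77}=\frac58-\frac1{616}$. On the critical line, a piece of $L(s,\pi)$ of length $N$ has mean square $\ll T^\eps\min(T+N,T^{4/3})$, by the mean value theorem and \cite{DLY}. This yields the abscissa $\frac58$ exactly, the critical length being $N=T^{4/3}$. It would give an upper bound $X^{7/4+\eps}$ in Theorem \ref{main}, but no asymptotic formula.
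\end{rmq}

\begin{rmq}
The length $N=T^{4/3}$ corresponds to shifted convolution sums averaged over $N^{1/4}$ shifts. For Maass forms, R.~Pal and S.~Pal \cite{PP} state a power saving with as few as $N^{1/6+\eps}$ shifts, which would lead to an abscissa smaller than ours. We do not use their estimate. In its outline, the weight produced by Poisson summation is treated as independent of the two moduli, and we could not justify this step. Below, that dependence is kept and is a source of cancellation.
\end{rmq}

\subsection{Sketch of the proof}

The general scheme for Theorem \ref{gl3} is that of Aggarwal, Leung and Munshi \cite{ALM}, as developed in \cite{Pal,DLY}. The mean square of a Dirichlet polynomial of length $N$ is controlled by additive twists with frequency at most $T/N$. We approximate these frequencies by fractions $a/c$, whose numerators are necessarily small, and apply the Voronoi formula. This leads to sums
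\[
\sum_{c\sim C}\sum_{a\leq A}\Big|\sum_{m\in J}\alpha_m\frac{S(\overline a,m;c)}{\sqrt c}\Big|^2,
\]
where $J$ is an interval of length a little below $C^2$. We need to save a power over the classical large sieve.

Treating each $a$ separately, as in \cite{DLY}, just fails at the critical length, where $A\approx C^{1/4}$ and $J$ lies near $C^3$. There we keep the sum over $a$, as is also done in \cite{PP}. After duality, Poisson summation and reciprocity, we reach a Gram matrix whose entries are trigonometric polynomials in the difference of two moduli, with Farey fractions of order $A$ as frequencies. Their second moment again gives nothing. The new step is to use their fourth moment, which is accessible because $A^4\approx C$, and this gives a power saving.

Section \ref{prelim} collects the tools. Section \ref{sieve} proves the large sieve inequality, and Section \ref{mean} deduces Theorem \ref{gl3}. Theorems \ref{main}--\ref{star} are proved in Section \ref{RS}, by the Mellin--Plancherel method of \cite[\S12.5]{Tit}.

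\bigbreak\noindent
\textbf{Notations}: We write $e(x)=e^{2\pi ix}$, and $n\sim N$ means $N\leq n<2N$. A star restricts a sum to invertible classes, and $\overline a$ is the inverse of $a$ for the relevant modulus. We put $\Kl(m;c)=c^{-1/2}S(1,m;c)$, so that $\Kl(\overline am;c)=c^{-1/2}S(\overline a,m;c)$. The Mellin transform is $\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm of a vector or the operator norm of a matrix. Implied constants may depend on $f$, $\pi$, fixed weights and $\eps$, and the value of $\eps$ may change from line to line.

\section{Preliminaries and background}\label{prelim}
\subsection{Standard analytic tools}

\begin{lemma}\label{tools}
The following estimates hold.
\begin{enumerate}
\item If the real numbers $\xi_r$ satisfy $|\xi_r-\xi_{r'}|\geq\delta_r$ for $r'\neq r$, then for any interval $I$,
\[
\int_I\Big|\sum_r\alpha_re^{i\xi_rt}\Big|^2dt=\sum_r|\alpha_r|^2\big(|I|+O(\delta_r^{-1})\big).
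\]
\item If the $\xi_r$ are $\delta$-spaced modulo $1$, with $\delta\leq1$, and $m$ runs over the integers of an interval $J$, then the matrix $(e(m\xi_r))$ has squared norm $\ll|J|+\delta^{-1}$.
\item For $Y\geq1$,
\[
\int_{-Y}^Y\Big|\sum_m\alpha_mm^{it}\Big|^2dt\ll Y^2\int_0^\infty\Big|\sum_{y<m\leq ye^{1/Y}}\alpha_m\Big|^2\frac{dy}y .
\]
\item If the points $\omega_r$ are $\delta$-spaced in an interval $I$ with $|I|\geq\delta$, then $\sum_r|F(\omega_r)|\ll\int_I(\delta^{-1}|F|+|F'|)$.
\item If $\phi$ is real and $|\phi''|\asymp\Lambda$ on an interval of length $O(Z)$, with $Z\geq1$, then $\sum_ye(\phi(y))\ll Z\Lambda^{1/2}+\Lambda^{-1/2}$, the sum being over that interval.
\item Let $s(r)$ be the squarefull part of $r$. For any character $\psi$ modulo $r$,
\[
\sums_{j\,(r)}\psi(j)e\Big(\frac{j+\overline j}r\Big)\ll r^{1/2+\eps}s(r)^{1/2}.
\]
Moreover $\sum_{r\leq R}s(r)^{1/2}\ll R^{1+\eps}$.
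\end{enumerate}
\end{lemma}

\begin{proof}
Parts 1 and 2 are the Montgomery--Vaughan mean value theorem \cite{MV} and the large sieve \cite[Chapter 7]{IK}. Part 3 is Gallagher's lemma \cite{Gal}. Part 4 follows from the fundamental theorem of calculus, and part 5 is \cite[Theorem 5.9]{Tit}. For part 6, factor the sum by the Chinese remainder theorem. Use Weil's bound at the primes dividing $r$ exactly once and the trivial bound elsewhere. Finally, $\sum_{r\leq R}s(r)^{1/2}\leq R\sum s^{-1/2}\ll R\log 2R$, where $s\leq R$ runs over the squarefull numbers.
\end{proof}

The next lemma passes between additive and multiplicative frequencies.

\begin{lemma}\label{freq}
Fix $\eta>0$ and let $N^\eta\leq Y\leq N$. Let $\alpha_n\ll N$ be supported on $[N,2N]$, and put $S(\beta)=\sum\alpha_ne(n\beta)$ and $D(t)=\sum\alpha_nn^{-1/2-it}$. Then
\[
\int_{|t|\leq Y}|D(t)|^2dt\ll1+\int_{|\beta|\leq Y/N}|S(\beta)|^2d\beta\ll1+\int_{|t|\leq30Y}|D(t)|^2dt .
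\]
\end{lemma}

\begin{proof}
Let $V$ be smooth, supported on $[\frac12,3]$ and equal to $1$ on $[1,2]$. Put $g_t(x)=V(x/N)x^{-1/2-it}$, so that $D(t)=\int\widehat{g_t}(\beta)S(\beta)d\beta$. For $|t|\leq Y$ and $|\beta|\geq Y/N$, integration by parts gives $\widehat{g_t}(\beta)\ll_jN^{1/2}(N|\beta|)^{-j}$. Hence
\[
D(t)=\int V(x/N)F(x)x^{-1/2-it}dx+O(N^{-1}),\qquad F(x)=\int_{|\beta|\leq Y/N}S(\beta)e(-\beta x)d\beta .
\]
The first inequality follows from Plancherel's theorem for the Mellin and Fourier transforms.

Similarly, $S(\beta)=\frac1{2\pi}\int h_\beta(t)D(t)dt$ with $h_\beta(t)=\int V(x/N)e(\beta x)x^{-1/2+it}dx$. For $|\beta|\leq Y/N$ and $|t|\geq30Y$ we have $h_\beta(t)\ll_jN^{1/2}|t|^{-j}$. We truncate the $t$-integral and apply Plancherel's theorem twice, as before.
\end{proof}

The following fourth moment bound is close in spirit to the estimates for sums of fractions in \cite{MV2}.

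\begin{lemma}\label{fourth}
Let $A\geq1$. For each $a\leq A$, let $\beta_a$ be a function on $\Q/\Z$ supported on the fractions of exact denominator $a$, with $\|\beta_a\|\leq E$. Then
\[
\sum_{|k|\leq K}\Big|\sum_{a\leq A}\sum_\rho\beta_a(\rho)e(k\rho)\Big|^4\ll A^{2+\eps}(K+A^4)E^4 .
\]
\end{lemma}

\begin{proof}
The square of the inner double sum has frequencies with denominators at most $A^2$. By Lemma \ref{tools}(2), it is enough to prove
\begin{equation}\label{conv}
\Big\|\sum_{a_1,a_2}\beta_{a_1}*\beta_{a_2}\Big\|\ll A^{1+\eps}E^2 .
\end{equation}
Write $g=(a_1,a_2)$ and $a_i=gb_i$. A sum of two reduced fractions with denominators $a_1,a_2$ has exact denominator $gb_1b_2/h$, for some $h\mid g$ with $(h,b_1b_2)=1$. For such an $h$, let $F_{a_1,a_2,h}$ be the restriction of $\beta_{a_1}*\beta_{a_2}$ to this denominator.

Let $G=g^{-1}\Z/\Z$. Each coset of $G$ in $(gb_1b_2)^{-1}\Z/\Z$ is, in exactly one way, the sum of a coset in $a_1^{-1}\Z/\Z$ and a coset in $a_2^{-1}\Z/\Z$. On it, $|\beta_{a_1}*\beta_{a_2}|$ is at most the product of the norms of $\beta_{a_1}$ and $\beta_{a_2}$ on those two cosets. It contains at most $(g,gb_1b_2/h)=g/h$ points of denominator $gb_1b_2/h$. Therefore $\|F_{a_1,a_2,h}\|^2\leq(g/h)E^4$.

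For fixed $h$, a given denominator $(g/h)b_1b_2$ arises from $O(A^\eps)$ pairs $(a_1,a_2)$. Writing $g=hg_1$, we get
\[
\Big\|\sum_{a_1,a_2}F_{a_1,a_2,h}\Big\|^2\ll A^\eps E^4\sum_{g_1\leq A}g_1\Big(\frac A{hg_1}\Big)^2\ll\frac{A^{2+\eps}E^4}{h^2}.
\]
Taking square roots and summing over $h\leq A$ gives \eqref{conv}.
\end{proof}

\subsection{The Voronoi summation formula}

Let $\pi$ be as in Theorem \ref{gl3}, with Fourier coefficients $\lambda_\pi(m,n)$, and put $\lambda_\pi(n)=\lambda_\pi(1,n)$. Rankin--Selberg theory gives $\sum_{n\leq x}|\lambda_\pi(n)|^2\ll x^{1+\eps}$. We also have $|\lambda_\pi(m,1)|=|\lambda_\pi(m)|$ and the Hecke relation $\lambda_\pi(m,d)=\sum_{l\mid(m,d)}\mu(l)\lambda_\pi(m/l,1)\lambda_\pi(1,d/l)$. These imply
\begin{equation}\label{coeff}
\sum_{m,d\leq x}\frac{|\lambda_\pi(m,d)|^2}{md}\ll x^\eps .
\end{equation}

For $(a,q)=1$ and $\psi\in C_c^\infty(0,\infty)$, the formula of Miller and Schmid \cite[Theorem 1.18]{MS} can be written
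\[
\sum_n\lambda_\pi(n)e\Big(\frac{an}q\Big)\psi(n)=q\sum_\pm\sum_{d\mid q}\sum_{m\geq1}\frac{\lambda_\pi(m,d)}{dm}S\Big(\overline a,\pm m;\frac qd\Big)\frac1{2\pi i}\int_{(1/2)}\Big(\frac{d^2m}{q^3}\Big)^s\gamma_\pm(s)\widetilde\psi(s)ds .
\]
It holds for every archimedean type. The $\gamma_\pm$ are fixed linear combinations of the archimedean $\gamma$-factors of $\pi$ and of its twist by the sign character. They are holomorphic for $\Re(s)\leq\frac12$. In any fixed vertical strip, Stirling's formula gives
\begin{equation}\label{gamma}
\gamma_\pm(\sigma+it)\ll(1+|t|)^{3(1/2-\sigma)},
\end{equation}
provided that $\sigma\leq\frac12$ or that $|t|$ is large.

Fix a smooth function $W$ supported on $[1,2]$ and set
\[
D_N(t;a/q)=\sum_n\lambda_\pi(n)e\Big(\frac{an}q\Big)n^{-1/2-it}W\Big(\frac nN\Big).
\]

\begin{lemma}\label{voronoi}
We have
\[
D_N(t;a/q)=\sum_\pm\sum_{d\mid q}\sum_{m\geq1}\frac{\lambda_\pi(m,d)}{\sqrt{dm}}\Kl\Big(\pm\overline am;\frac qd\Big)\Big(\frac{d^2m}{q^3}\Big)^{it}\Psi_\pm\Big(\frac{d^2mN}{q^3};t\Big),
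\]
where
\begin{equation}\label{Psi}
\Psi_\pm(y;t)=\frac1{2\pi i}\int_{(0)}\widetilde W(z)y^z\gamma_\pm(\tfrac12+it+z)dz .
\end{equation}
For every $j\geq0$ we have $\Psi_\pm(y;t)\ll_j((1+|t|)^3/y)^j$. If $|t|$ is large and $y\leq|t|^3$, then also $\Psi_\pm(y;t)\ll_j(y/|t|^3)^j+|t|^{-j}$.
\end{lemma}

\begin{proof}
Take $\psi(x)=x^{-1/2-it}W(x/N)$ in the Voronoi formula. The function $\widetilde W$ is entire and decays rapidly in vertical strips. For the first bound, move the contour to $\Re(z)=-j$ and use \eqref{gamma}. For the second, move only the part $|\Im(z)|\leq|t|/2$ to $\Re(z)=j$.
\end{proof}

\section{A large sieve inequality for Kloosterman sums}\label{sieve}

For an interval $J\subset\R$, let $\cN(A,C;J)$ be the least constant such that
\[
\sum_{c\sim C}\ \sum_{\substack{0\leq a\leq A\\(a,c)=1}}\Big|\sum_{m\in J}\alpha_m\Kl(\overline am;c)\Big|^2\leq\cN(A,C;J)\|\alpha\|^2
\]
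for all $\alpha$. It is increasing and subadditive in $J$. In this section we prove the following.

\begin{proposition}\label{LS}
For all $A\geq0$ and $C\geq\frac12$,
\begin{equation}\label{LS0}
\cN(A,C;J)\ll(1+A/C)(|J|+C^2).
\end{equation}
Suppose that $C\geq2$, that $A,L\in[1,C]$, and that $J\subset[x-C^2/L,\,x+C^2/L]$ for some real $x\neq0$. Then
\begin{equation}\label{LS1}
\cN(A,C;J)\ll C^\eps\Big(\frac{AC^2}L+A^{3/2}L|x|^{1/2}+A^{3/2}CL^{1/2}+\frac{A^{1/2}C^3}{L|x|^{1/2}}\Big)
\end{equation}
and, with $\xi=|x|L^2/C^3$,
\begin{equation}\label{LS2}
\cN(A,C;J)\ll C^{2+\eps}\Big(\frac1L+A^{7/8}\Big(\frac LC\Big)^{1/4}\Big(1+\frac{A^4L}C\Big)^{1/8}\big(\xi^{3/8}+\xi^{-1/4}\big)\Big).
\end{equation}
\end{proposition}

The bound \eqref{LS1} is essentially due to Dasgupta, Leung and Young \cite{DLY}. We include a short version of their argument, in the form that we need. The bound \eqref{LS2} is the one that takes us past $\frac58$.

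For \eqref{LS0}, Plancherel's formula modulo $c$ gives
\[
\sums_{a\,(c)}\Big|\sum_m\alpha_m\Kl(\overline am;c)\Big|^2\leq\sums_{u\,(c)}\Big|\sum_m\alpha_me\Big(\frac{um}c\Big)\Big|^2,
\]
and Lemma \ref{tools}(2) applies.

\subsection{Smoothing out the sum}

We shall separate variables by means of the following remark. If the entries of a matrix are multiplied by $\int u_\tau(i)v_\tau(j)d\mu(\tau)$, with $|u_\tau|,|v_\tau|\leq1$, then its norm grows by a factor at most the total variation of $\mu$.

Put $M=C^2/L$. Fix an even function $U\geq0$ such that $U\geq1$ on $[-1,1]$ and $\widehat U$ is smooth and supported on $[-\frac14,\frac14]$. By duality we have to bound
\[
\Sigma=\sum_mU\Big(\frac{m-x}M\Big)\Big|\sum_{a,c}\frac{\beta(a,c)}{\sqrt c}\sums_{u\,(c)}e\Big(\frac{um+\overline{au}}c\Big)\Big|^2,
\]
where $\|\beta\|=1$ and $\beta$ is supported on $1\leq a\leq A$, $c\sim C$, $(a,c)=1$. Poisson summation gives
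\begin{equation}\label{poisson}
\Sigma=M\sum_{|n|\leq L}\ \sum_{a,c,a',c'}\frac{\beta(a,c)\overline{\beta(a',c')}}{\sqrt{cc'}}\widehat U\Big(\frac{Mn}{cc'}\Big)e\Big(\frac{xn}{cc'}\Big)\sum_{uc'-u'c=n}e\Big(\frac{\overline{au}}c-\frac{\overline{a'u'}}{c'}\Big).
\end{equation}
Here $u$ runs over a reduced system of residues modulo $c$, and $u'$ over all integers prime to $c'$.

If $n=0$, then $c=c'$ and $u=u'$. The numerators $a$ are distinct modulo $c$, so this term is $O(M)$ by Plancherel's formula. The terms $n$ and $-n$ are complex conjugates. We may therefore suppose $1\leq n\leq L$.

Choose integers $v,w$ with $uv-wc=1$. The primitive solutions of $uc'-u'c=n$ are
\[
(u',c')=n(w,v)-j(u,c),\qquad(j,n)=1 .
\]
Adding $(u,c)$ to $(w,v)$ increases $j$ by $n$, so exactly one choice of $(w,v)$ gives $1\leq j\leq n$. Define $j'\in[1,n]$ and $l\in\Z$ by $ln-jj'=1$. Then $(w',v')=j'(w,v)-l(u,c)$ satisfies $u'v'-w'c'=1$. Thus the inverses of $u$ modulo $c$ and of $u'$ modulo $c'$ are
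\[
v=\frac{c'+jc}n,\qquad v'=\frac{j'c'-c}n .
\]
For given $c,c'$, the last sum in \eqref{poisson} is therefore a sum over the invertible classes $j$ modulo $n$ for which $v$ is an integer prime to $c$.

We remove the condition $(v,c)=1$ by M\"obius inversion. A common divisor $g$ of $v$ and $c$ also divides $c'$ and $v'$, and we write $c=gq$, $c'=gq'$. Put
\[
P=C/g,\qquad X=xn/g^2,\qquad\Theta=|X|/P^2=|x|n/C^2 .
\]
We are led to the matrix $\mathbf K_{n,g}$, indexed by the coprime pairs $(a,q)$ with $a\leq A$ and $q\sim P$, whose entries are
\begin{equation}\label{K}
e\Big(\frac X{qq'}\Big)\sums_{\substack{j\,(n)\\ n\mid q'+jq}}e\Big(\frac{\overline av}q-\frac{\overline{a'}v'}{q'}\Big),\qquad v=\frac{q'+jq}n,\quad v'=\frac{j'q'-q}n .
\end{equation}
The weight $C(cc')^{-1/2}\widehat U(Mn/cc')$ is a function of $cc'/C^2\in[1,4]$ with bounded derivatives. Mellin inversion removes it at a bounded cost. Since $\sum_g\sum_{a,q}|\beta(a,gq)|^2\ll C^\eps$, we obtain
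\begin{equation}\label{reduce}
\cN(A,C;J)\ll\frac{C^2}L+\frac{C^{1+\eps}}L\sum_{1\leq n\leq L}\max_g\|\mathbf K_{n,g}\| .
\end{equation}

\subsection{A single numerator}

The argument above also applies to each value of $a$ separately, with $\mathbf K_{n,g}$ replaced by its block $a'=a$. Put $r=an$.

Adding $n$ to $j$ adds $q$ to $v$ and leaves \eqref{K} unchanged. As $(a,q)=1$, there is a unique lift of $j$ modulo $r$ for which $a\mid v$. We lift $j'$ in the same way, so that $a\mid v'$. Then $r$ divides $q'+jq$ and $j'q'-q$, hence also $(jj'+1)q$. Since $n\mid jj'+1$ and $(a,q)=1$, we get $jj'\equiv-1\pmod r$. Moreover $e(\overline av/q)=e(v/aq)$, and similarly for $v'$. So the entry \eqref{K} equals
\[
e\Big(\frac X{qq'}\Big)e\Big(\frac{q'/q+q/q'}r\Big)F(q,q'),\qquad F(q,q')=\sums_{\substack{j\,(r)\\ q'\equiv-jq\,(r)}}e\Big(\frac{j+\overline j}r\Big).
\]
Mellin inversion removes the middle factor at a bounded cost.

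As an operator on $\ell^2(\Z/r\Z)$, the kernel $F$ is a linear combination of the commuting unitary operators of dilation by $-j$. Its eigenvalues are, up to sign, the sums in Lemma \ref{tools}(6). Hence $\|F\|\ll r^{1/2+\eps}s(r)^{1/2}$.

Next write $e(X/qq')=\int\phi(\tau)(qq'/P^2)^{i\tau}d\tau$, by Mellin inversion with a smooth cutoff. The second derivative test for integrals gives $\phi(\tau)\ll(1+\Theta)^{-1/2}$. Integration by parts gives $\phi(\tau)\ll|\tau|^{-3}$ once $|\tau|$ exceeds a large multiple of $1+\Theta$. Within a class modulo $r$, the numbers $\log q$ are $\gg r/P$ apart. We apply the bound for $\|F\|$, then the Cauchy--Schwarz inequality, then Lemma \ref{tools}(1) in each class. This shows that the block has norm
\[
\ll\|F\|\,\frac{1+\Theta+P/r}{(1+\Theta)^{1/2}}\ll C^\eps s(an)^{1/2}\Big((an)^{1/2}+\frac{n(a|x|)^{1/2}}C+\frac{C^2}{n(a|x|)^{1/2}}\Big).
\]
By Lemma \ref{tools}(6) and the divisor bound, $\sum_{a\sim A_1}\sum_{n\sim L_1}s(an)^{1/2}\ll(A_1L_1)^{1+\eps}$. Inserting these estimates in \eqref{reduce} and summing over $a\leq A$ proves \eqref{LS1}.

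\subsection{Averaging over the numerators}

Put $Z=C/n\geq1$ and $\xi_n=\Theta/Z=|x|n^2/C^3$.

\begin{lemma}\label{key}
We have
\[
\|\mathbf K_{n,g}\|\ll C^{1+\eps}A^{7/8}Z^{-1/4}(1+A^4/Z)^{1/8}\big(\xi_n^{3/8}+\xi_n^{-1/4}\big).
\]
\end{lemma}

\begin{proof}
We treat the at most $n$ values of $j$ in \eqref{K} separately. The condition $n\mid q'+jq$ matches the classes of $q$ and $q'$ modulo $n$ bijectively, so the matrix for one $j$ is a direct sum of blocks. In one block, write $q=q_0+ny$ and $q'=q_0'+ny'$. The integers $y,y'$ run over intervals of length $Z_1=P/n\leq Z$.

By reciprocity,
\[
e\Big(\frac{\overline av}q\Big)=e\Big(-\frac{v\overline q}a\Big)e\Big(\frac{q'}{anq}+\frac j{an}\Big),\qquad v=y'+\frac{q_0'+jq}n .
\]
There is a similar formula for the other factor, with $v'=-y+(j'q'-q_0)/n$. Taylor expansion removes $e(q'/anq)$ and $e(q/a'nq')$ at a bounded cost. Unimodular factors depending only on the row or only on the column do not affect the norm. Thus $\|\mathbf K_{n,g}\|\ll n\max\|\mathbf B\|$, where $\mathbf B$ has entries
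\[
e\Big(-\frac{y'\overline q}a-\frac{y\overline{q'}}{a'}+\frac X{qq'}\Big).
\]
Let $\Gamma$ be the Gram matrix of the columns of $\mathbf B$ with a given $a'$. Then
\begin{equation}\label{gram}
\|\mathbf B\|^2\leq A\max_{a'}\|\Gamma\| .
\end{equation}

Consider two columns $y_1,y_2$ and put $q_i=q_0'+ny_i$. We have $\Gamma(y_1,y_2)=\Phi(k;\nu,\omega)$, where
\[
\Phi(k;\nu,\omega)=\sum_{a\leq A}\ \sum_{y:\,(q,a)=1}e\Big(-\frac{k\overline q}a+\nu y+\frac{\omega P}q\Big)
\]
and
\[
k=y_1-y_2,\qquad\nu=\frac{\overline{q_2}-\overline{q_1}}{a'},\qquad\omega=-\frac{Xnk}{Pq_1q_2}.
\]
The diagonal of $\Gamma$ has norm $O(AZ)$. For $K\leq Z_1$ a power of two, let $\Gamma_K$ be the part of $\Gamma$ with $|k|\sim K$. On this part $|\omega|\asymp\Omega$, where $\Omega=\Theta K/Z_1\leq\Theta$.

We first regard $k,\nu,\omega$ as independent variables, with $|\omega|\asymp\Omega$. The second derivative of $\omega P/q$ with respect to $y$ has size $\Omega/Z_1^2$. Plancherel's formula modulo $a$ and Lemma \ref{tools}(5) give
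\[
\sum_{u\,(a)}\Big|\sum_{y:\,q\equiv u\,(a)}e\Big(\nu y+\frac{\omega P}q\Big)\Big|^2=\frac1a\sum_{h\,(a)}\Big|\sum_ye\Big(\frac{hq}a+\nu y+\frac{\omega P}q\Big)\Big|^2\ll E^2,
\]
where $E^2=\Omega+Z_1^2/\Omega$. Lemma \ref{fourth} then yields
\begin{equation}\label{Phi4}
\sum_{|k|\sim K}|\Phi(k;\nu,\omega)|^4\ll A^{2+\eps}(K+A^4)E^4 .
\end{equation}
The same bound holds for $\partial\Phi/\partial\omega$, since the extra weight $P/q$ is removed by partial summation.

We now return to the matrix. The parameter $\nu$ takes at most $A$ values modulo $1$. For fixed $k$, the values of $\omega$ attached to different $y_2$ are $\gg\Omega/Z_1$ apart. We sum over all possible $\nu$ and apply Lemma \ref{tools}(4) to $\Phi^4$ on the set $|\omega|\asymp\Omega$. Then we sum over $k$, using \eqref{Phi4} and H\"older's inequality. The result is
\[
\sum_{y_1,y_2}|\Gamma_K(y_1,y_2)|^4\ll A^{3+\eps}(Z+\Theta)(Z+A^4)E^4 .
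\]

If the indices are cut into intervals of length $2K$, then $\Gamma_K$ is block tridiagonal. Its norm is therefore at most three times the largest Hilbert--Schmidt norm of a block. Each block has $O(K^2)$ entries, so
\[
\|\Gamma_K\|\ll K^{1/2}\Big(\sum_{y_1,y_2}|\Gamma_K(y_1,y_2)|^4\Big)^{1/4}.
\]
Finally, $KE^2=\Theta K^2/Z_1+Z_1^3/\Theta\leq Z^2(\xi_n+\xi_n^{-1})$. Summing over $K$, we find
\[
\|\Gamma\|\ll C^\eps A^{3/4}Z^{5/4}(Z+A^4)^{1/4}\big(\xi_n^{3/4}+\xi_n^{-1/2}\big),
\]
and this also dominates the diagonal. The lemma follows from \eqref{gram} and $n=C/Z$.
\end{proof}

For $n\leq L$, the bound in Lemma \ref{key} is at most $(L/n)^{1/4}$ times its value at $n=L$. Hence \eqref{reduce} gives \eqref{LS2}, and Proposition \ref{LS} is proved.

\section{Mean values of $\GL(3)$ $L$-functions}\label{mean}

In this section we prove Theorem \ref{gl3}. Put $\vartheta=\frac{19}{77}$.

\begin{proposition}\label{poly}
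For $T\geq1$ and $\frac12\leq N\leq T^{11/7}$,
\[
I:=\int_{-T}^T|D_N(t;0)|^2dt\ll T^{1+\eps}N^\vartheta .
\]
\end{proposition}

Put $H=N/T$. If $H\leq N^\vartheta$ or $N$ is bounded, the proposition follows from Lemma \ref{tools}(1). So we assume that $N$ is large and that $N^\vartheta<H\leq N^{4/11}$. Define
\[
R=HN^{-\vartheta},\qquad L=\begin{cases}R&\text{if }H\leq N^{20/77},\\N^{10/77}&\text{otherwise,}\end{cases}\qquad Q=(NL)^{1/3}.
\]
Then $1\leq R\leq N^{9/77}$, $R\leq L\leq N^{10/77}$ and $N^{1/3}\leq Q\leq N^{29/77}$. We must show that $I\ll N^{1+\eps}/R$.

\subsection{Reduction to the large sieve}

By Lemma \ref{freq},
\[
I\ll1+\int_{|\alpha|\leq1/H}\Big|\sum_n\lambda_\pi(n)W(n/N)e(n\alpha)\Big|^2d\alpha .
\]
By Dirichlet's theorem, each such $\alpha$ is within $1/(qQ)$ of a reduced fraction $a/q$ with $q\leq Q$, and then $|a|\leq2q/H$. We split the denominators into dyadic ranges $q\sim\lambda Q$, with $\lambda\leq1$, and apply Lemma \ref{freq} on each arc. This gives
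\[
I\ll Q^2+N^\eps\max_\lambda\sum_{q\sim\lambda Q}\ \sum_{\substack{|a|\leq A\\(a,q)=1}}\int_{|t|\leq30N/(\lambda Q^2)}|D_N(t;a/q)|^2dt,\qquad A=\frac{4\lambda Q}H .
\]
Note that $Q^2\leq N/R$.

We cut the integral into a central range $|t|\leq Y$ and $O(\log N)$ outer ranges $|t|\sim Y$. Writing
\[
Y=\frac{\kappa N}{(\lambda Q)^2},
\]
we take $\kappa=\min(30\lambda,1/R)$ in the central range, and $1/R\leq\kappa\leq30\lambda$ in the outer ranges. In all cases $Y\geq N/(RQ^2)\geq N^{10/77}$.

Now apply Lemma \ref{voronoi}, and put
\[
x_d=\frac{(\lambda QY)^3}{Nd^2}=\Big(\frac\kappa\lambda\Big)^3\frac N{Ld^2}.
\]
Up to a negligible error we may impose $m\leq N^\eps x_d$. In an outer range we may also impose $m\geq N^{-\eps}x_d$. These conditions do not depend on $a$, $q$ or $t$.

We split $m$ into dyadic ranges $m\sim x$ and insert \eqref{Psi}, where $\gamma_\pm\ll1$. We then apply the Cauchy--Schwarz inequality to the $z$-integral and to the sums over $d\mid q$ and $x$. Writing $q=cd$, we are left with
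\[
N^\eps\sum_{d\leq2Q}\sum_x\ \sum_{c\sim\lambda Q/d}\ \sum_{\substack{|a|\leq A\\(a,c)=1}}\int_{-2Y}^{2Y}\Big|\sum_{m\sim x}\alpha_{m,d}\,m^{it}\Kl(\pm\overline am;c)\Big|^2dt,
\]
where $|\alpha_{m,d}|\leq|\lambda_\pi(m,d)|(dm)^{-1/2}$. By Lemma \ref{tools}(3) and \eqref{coeff}, it is enough to prove
\begin{equation}\label{goal}
Y\cN(A,C;J)\ll N^{1+\eps}/R,\qquad C=\lambda Q/d,
\end{equation}
for every interval $J\subset\pm[x,2x]$ of length $O(x/Y)$. We record that $YC^2=\kappa N/d^2$ and $x\ll N^{1+\eps}/(Ld^2)$.

\subsection{Final computations}

The classical bound \eqref{LS0} gives
\[
Y\cN(A,C;J)\ll\frac{N^{1+\eps}}{d^2}\Big(1+\frac dH\Big)\Big(\frac1L+\kappa\Big).
\]
This proves \eqref{goal} in the central range, and also when $d>R^{1/2}$.

It remains to treat an outer range with $d\leq R^{1/2}$. There $x=x_dN^{O(\eps)}$ and $\lambda\geq1/(30R)$. In particular $C\geq2$, so $a=0$ does not occur and we may assume $A\geq1$. Put $L_1=30\lambda L$. Then $A,L_1\in[1,C]$ and
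\[
\frac xY\ll N^\eps\frac{\kappa^2Q^2}{\lambda Ld^2}\ll N^\eps\frac{C^2}{L_1}.
\]
After cutting $J$ into $O(N^\eps)$ pieces, we may apply \eqref{LS1} and \eqref{LS2} with $L_1$ in place of $L$.

\smallbreak\noindent
\emph{First case: $H\leq N^{20/77}$.} Here $L=R\leq N^{1/77}$, and we use \eqref{LS2}. We have $L_1/C=30dL/Q$ and $\xi=d\kappa^3\lambda^{-4}N^{O(\eps)}$. Put
\[
\rho=\Big(\frac QH\Big)^{7/8}\Big(\frac LQ\Big)^{1/4}\Big(1+\Big(\frac QH\Big)^4\frac LQ\Big)^{1/8}.
\]
Since $\kappa\ll\lambda\leq1$, we obtain
\[
Y\cN(A,C;J)\ll N^{1+\eps}\Big(\frac\kappa{\lambda L}+\rho\big(\kappa^{17/8}\lambda^{-5/8}+\kappa^{1/4}\lambda^{15/8}\big)\Big)\ll N^{1+\eps}\Big(\frac1L+\rho\Big).
\]
Now $Q/H=N^{20/231}L^{-2/3}$ and $Q/L=N^{1/3}L^{-2/3}$, so that
\[
(\rho L)^2\ll N^{-1/66}L^{7/6}+N^{-1/84}L^{2/3}\ll1 .
\]
This proves \eqref{goal}.

\smallbreak\noindent
\emph{Second case: $N^{20/77}<H\leq N^{28/77}$.} Here $Q=N^{29/77}$, and we use \eqref{LS1}. Using $Q^3=NL$ and $\kappa\geq1/R$, its four terms give respectively
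\[
Y\cN(A,C;J)\ll N^{1+\eps}\Big(\frac Q{HL}+\frac Q{H^{3/2}}+\frac{(QL)^{1/2}}{H^{3/2}}+\Big(\frac RH\Big)^{1/2}\Big).
\]
Each term in the bracket is at most $1/R$, because $Q/L=N^\vartheta$, $L\leq Q\leq N^\vartheta H^{1/2}$ and $R^3\leq H$. This proves \eqref{goal}, and with it Proposition \ref{poly}.

\begin{proof}[Proof of Theorem \ref{gl3}]
Let $\sigma=\frac{48}{77}$ and $|t|\sim T$, with $T$ large. The approximate functional equation \cite[Theorem 5.3]{IK}, a smooth partition of unity and Mellin inversion give
\[
L(\sigma+it,\pi)\ll1+T^\eps\sum_{N,W}\big(N^{1/2-\sigma}+T^{3/2-3\sigma}N^{\sigma-1/2}\big)\int_{|v|\leq T^\eps}|D_N(t+v;0)|\,dv .
\]
Here $N\leq T^{3/2+\eps}$ takes $O(\log T)$ values, and $W$ is one of two fixed weights. The bracket is $\ll T^\eps N^{1/2-\sigma}=T^\eps N^{-\vartheta/2}$. The theorem now follows from Proposition \ref{poly}.
\end{proof}

\section{Mean square of the Rankin--Selberg error term}\label{RS}

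We assume RH throughout this section. By \cite{GJ}, Theorem \ref{gl3} applies to $\pi=\sym^2f$. Put $\sigma_0=\frac{48}{77}$. RH gives $\zeta(\sigma_0+it)\ll(1+|t|)^\eps$ by \cite[\S14.2]{Tit}. Hence, for every $\eps>0$,
\begin{equation}\label{L2}
\int_\R|\cZ(\sigma_0+it)|^2(1+|t|)^{-1-\eps}dt<\infty .
\end{equation}
Since $c_n=\sum_{d\mid n}\lambda_\pi(d)$, we also have $\sum_{n\leq x}c_n^2\ll x^{1+\eps}$.

The functional equation reads
\[
\cZ(s)=\chi(s)\cZ(1-s),\qquad\chi(s)=\prod_{j=1}^4\frac{\Gamma_\R(1-s+\mu_j)}{\Gamma_\R(s+\mu_j)},\qquad\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2).
\]
Here $(\mu_j)=(0,1,k-1,k)$ if $f$ is holomorphic of weight $k$, and $(\mu_j)=(0,0,2it_f,-2it_f)$ if $f$ is a Maass form with spectral parameter $t_f\in\R$. The function $\chi$ is holomorphic for $\Re(s)<1$. In vertical strips, Stirling's formula gives
\begin{equation}\label{chi}
\chi(\sigma+it)=\epsilon_f\Big(\frac t{2\pi}\Big)^{2-4\sigma}\Big(\frac t{2\pi e}\Big)^{-4it}\big(1+O(1/t)\big)\qquad(t\to+\infty),
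\end{equation}
with $|\epsilon_f|=1$. The case $t\to-\infty$ follows by conjugation.

With $\varphi$ as in \eqref{kernel} below, put
\[
V_M(x)=\frac{x^{3/8}}{2\pi}\sum_{n\leq M}\frac{c_n}{n^{5/8}}\cos\big(8\pi(nx)^{1/4}+\varphi\big),
\qquad
\|F\|_X^2=X^{-7/4}\int_X^{2X}|F(x)|^2dx .
\]
The three theorems will be deduced from the following approximation.

\begin{proposition}\label{approx}
For $1\leq M\leq X^{1/10}$, we have $\|\Delta-V_M\|_X\ll X^{-1/1260}+M^{-1/10}$.
\end{proposition}

\subsection{Smoothing out the series}

Fix a small $\eps>0$ and put $\sigma_1=\frac38+\eps$. For $F$ square integrable on the line $\Re(s)=\sigma_1$, write $F^\vee(x)=\frac1{2\pi i}\int_{(\sigma_1)}F(s)x^sds$, in the $L^2$ sense. Plancherel's theorem gives
\begin{equation}\label{planch}
\|F^\vee\|_X^2\ll X^{2\eps}\int_\R|F(\sigma_1+it)|^2dt .
\end{equation}

Let $N=X^{49/100}$. Let $0\leq w\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\Re(s)=\sigma_1$, we move the contour in $\frac1{2\pi i}\int_{(2)}\cZ(1-s+z)N^z\widetilde w(z)dz$ to the line
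\[
\Re(z)=\sigma_0+\sigma_1-1=-\tfrac1{616}+\eps .
\]
We cross poles at $z=s$ and $z=0$, and obtain
\begin{equation}\label{split}
\frac{\cZ(s)}s=\frac{\chi(s)}s\Big(\sum_nc_nw(n/N)n^{s-1}-L(1,\sym^2f)N^s\widetilde w(s)-E(s)\Big),
\end{equation}
where
\begin{equation}\label{E}
E(\sigma_1+it)\ll N^{-1/616+\eps}\int_\R|\cZ(\sigma_0-it+iv)|(1+|v|)^{-10}dv .
\end{equation}
On this line $\chi(s)/s\ll(1+|t|)^{-1/2-4\eps}$. In view of \eqref{L2}, all three terms in \eqref{split} are square integrable.

We claim that $(\cZ(s)/s)^\vee=\Delta$ almost everywhere. Indeed, for $\psi\in C_c^\infty(0,\infty)$,
\[
\int_0^\infty\Big(\sum_{n\leq x}c_n\Big)\psi(x)\frac{dx}x=\frac1{2\pi i}\int_{(2)}\frac{\cZ(s)}s\widetilde\psi(s)ds .
\]
Moving the contour to $\sigma_1$, past the pole at $s=1$, proves the claim.

\subsection{Main term}

The first term of \eqref{split} contributes $\sum_nc_nw(n/N)n^{-1}\mathcal I(nx)$ to $\Delta(x)$, where
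\[
\mathcal I(y)=\frac1{2\pi i}\int_{(\sigma_1)}\chi(s)y^s\frac{ds}s .
\]
This converges as an improper integral, and the contour may be moved to $\Re(s)=\frac14+\eps$. On that line, for $y\geq1$, the error term of \eqref{chi} contributes $O(y^{1/4+\eps})$. The main term of \eqref{chi} has stationary points at $t=\pm2\pi y^{1/4}$. The method of stationary phase gives the familiar formula
\begin{equation}\label{kernel}
\mathcal I(y)=\frac{y^{3/8}}{2\pi}\cos\big(8\pi y^{1/4}+\varphi\big)+O\big(y^{1/4+\eps}\big)\qquad(y\geq1),
\end{equation}
with a real constant $\varphi$ depending only on $f$. For $x\sim X$, the contribution of the first term is therefore
\begin{equation}\label{first}
\frac{x^{3/8}}{2\pi}\sum_n\frac{c_nw(n/N)}{n^{5/8}}\cos\big(8\pi(nx)^{1/4}+\varphi\big)+O\big((NX)^{1/4+2\eps}\big).
\end{equation}

Consider finitely many real coefficients $\alpha_r$, indexed by numbers $r>0$. Let $\delta_r$ be the distance from $r^{1/4}$ to the nearest of the other numbers $\pm r'^{1/4}$. Lemma \ref{tools}(1) in the variable $x^{1/4}$, followed by integration by parts, gives
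\begin{equation}\label{trig}
\Big\|\frac{x^{3/8}}{2\pi}\sum_r\alpha_r\cos\big(8\pi(rx)^{1/4}+\varphi\big)\Big\|_X^2=\sum_r\alpha_r^2\Big(\frac{2^{7/4}-1}{14\pi^2}+O\Big(\frac1{\delta_rX^{1/4}}\Big)\Big).
\end{equation}
When the indices are integers, $\delta_n\gg n^{-3/4}$. So the difference between \eqref{first} and $V_M$ has norm
\[
\ll M^{-1/8+\eps}+N^{1/4}X^{-1/8+4\eps}\ll M^{-1/10}+X^{-1/500}.
\]

\subsection{Error terms}

The second term of \eqref{split} decays rapidly in vertical strips. Moving its contour to $\Re(s)=\eps$ shows that it contributes $O(X^{2\eps})$ to $\Delta(x)$.

For the third term, \eqref{E}, the Cauchy--Schwarz inequality and \eqref{L2} give
\[
\int_\R|E(\sigma_1+it)|^2(1+|t|)^{-1-8\eps}dt\ll N^{-1/308+2\eps}.
\]
By \eqref{planch}, its contribution has norm $\ll X^{2\eps}N^{-1/616}$. This is $\ll X^{-1/1260}$ if $\eps$ is small enough, and Proposition \ref{approx} follows.

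\subsection{Final computations}

\begin{proof}[Proof of Theorem \ref{main}]
Take $M=X^{1/10}$. By \eqref{trig},
\[
\|V_M\|_X^2=\frac{2^{7/4}-1}{14\pi^2}\sum_{n\geq1}\frac{c_n^2}{n^{5/4}}+O(X^{-1/50}).
\]
Proposition \ref{approx} gives $\|\Delta\|_X=\|V_M\|_X+O(X^{-1/1260})$. Squaring and summing over dyadic intervals proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
We argue as in \cite{HB}. Write $n=ml^4$ with $m$ fourth-power-free. By Besicovitch's theorem, the numbers $m^{1/4}$ are linearly independent over $\Q$. For fixed $M$, Weyl's criterion then shows that $x^{-3/8}V_M(x)$ converges in law to the part $ml^4\leq M$ of the random series. That series converges in $L^2$, since its terms are orthogonal. By Proposition \ref{approx},
\[
\limsup_{X\to\infty}\frac1X\int_1^Xx^{-3/4}|\Delta(x)-V_M(x)|^2dx\ll M^{-1/5}.
\]
Letting $M\to\infty$ finishes the proof.
\end{proof}

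\begin{proof}[Proof of Theorem \ref{star}]
Put $D=X^{1/700}$ and $M=X^{1/20}$. On RH, the function $1/\zeta(2s)$ is holomorphic and $\ll(1+|t|)^\eps$ for $\Re(s)\geq\frac14+\eps$. As before, it follows that $\Delta^*=(\cZ(s)/(s\zeta(2s)))^\vee$. On the line $\Re(s)=\sigma_1$, Perron's formula (see \cite[\S14.25]{Tit}) gives
\[
\frac1{\zeta(2s)}-\sum_{d\leq D}\frac{\mu(d)}{d^{2s}}\ll D^{-1/4+\eps}(1+|t|)^\eps .
\]
Thus \eqref{planch} shows that $\|\Delta^*-\sum_{d\leq D}\mu(d)\Delta(\cdot/d^2)\|_X\ll X^{2\eps}D^{-1/4}$. Since $\|F(\cdot/d^2)\|_X=d^{-3/4}\|F\|_{X/d^2}$, Proposition \ref{approx} gives
\[
\Big\|\Delta^*-\sum_{d\leq D}\mu(d)V_M(\cdot/d^2)\Big\|_X\ll X^{2\eps}D^{-1/4}+D^{1/4}(X/D^2)^{-1/1260}\ll X^{-1/3000}.
\]
The sum over $d$ has the shape considered in \eqref{trig}. Its coefficient $\alpha_r$ is the part $n\leq M$, $d\leq D$ of $b(r)$, and $\delta_r\gg M^{-3/4}D^{-4}$.

The solutions of $n/d^2=r$ are $(n,d)=(n_0l^2,d_0l)$ with $l\geq1$, where $(n_0,d_0)$ is the least solution. The Cauchy--Schwarz inequality in $l$ gives
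\[
\sum_r|b(r)-\alpha_r|^2\ll\sum_{n>M\text{ or }d>D}\frac{c_n^2}{n^{5/4}d^{3/2}}\sum_{l\mid d,\ l^2\mid n}l^{1+\eps}\ll M^{-1/5}+D^{-1/2}.
\]
The same computation shows that each series $b(r)$ converges absolutely and that $\sum_rb(r)^2$ is finite. The asymptotic formula now follows from \eqref{trig}, after summing over dyadic intervals.

Finally, let $d_0$ be the product of the primes up to $y$. Then
\[
b(d_0^{-2})=\mu(d_0)d_0^{-3/4}\sum_{(l,d_0)=1}\frac{\mu(l)c_{l^2}}{l^2}.
\]
The last sum tends to $1$ as $y\to\infty$, so the constant in the main term is positive.
\end{proof}

\end{document}
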